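\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathrsfs}
\usepackage[british]{babel}

\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\holim}{holim}
\newcommand*{\K}{\textup{K}}
\newcommand*{\KK}{\textup{KK}}
\newcommand*{\E}{\textup{E}}
\newcommand*{\FK}{\textup{FK}}
\newcommand*{\Ksp}{\mathbf{K}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\Q}{\mathbb{Q}}
\newcommand*{\Comp}{\mathbb{K}}
\newcommand*{\Mult}{\mathcal{M}}
\newcommand*{\F}{\mathscr{F}}
\newcommand*{\Oi}{\mathcal{O}_\infty}
\newcommand*{\Ot}{\mathcal{O}_2}
\newcommand*{\id}{\mathrm{id}}
\newcommand*{\into}{\rightarrowtail}
\newcommand*{\prto}{\twoheadrightarrow}
\newcommand*{\limone}{\varprojlim\nolimits^1}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
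\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\title[Classification without stability or units]
{Classification of $\mathcal O_\infty$-stable $C^*$-algebras and continuous
fields that are neither stable nor unital}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L35, 46L80, 19K35, 46L08}
\keywords{Kirchberg algebras, continuous fields, Hilbert modules, multiplier
algebras, $\K$-theory}

\begin{document}

\begin{abstract}
We classify all separable nuclear $\Oi$-stable $C^*$-algebras up to
isomorphism by ideal-related $\KK$-theory and a scale, without assuming that
they are stable or unital, and we determine the range of the scale. This
covers all separable continuous fields of Kirchberg algebras over
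finite-dimensional compact metrizable spaces. We also compute the $\K$-theory
of the multiplier algebra of every separable $\Oi$-stable $C^*$-algebra, and
thereby disprove a conjecture of Brown and Pedersen.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the classification of continuous fields of Kirchberg
algebras, and of separable nuclear $\Oi$-stable $C^*$-algebras in general, up
to isomorphism rather than stable isomorphism. A single Kirchberg algebra is
either stable or unital \cite{Zhang}. There is no such dichotomy for fields.
Unital and stable fibres can be mixed, and a field whose fibres are all unital
need not be unital. Kirchberg's isomorphism theorem \cite{Kirchberg,Gabe}
treats the stable algebras and the unital ones. We supply the invariant that
is needed for all the others.

Let $A$ be a separable $C^*$-algebra with primitive ideal space $X$, and let
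$A(U)$ be the ideal corresponding to an open set $U\subseteq X$. The sets $U$
for which $A/A(U)$ is unital form a filter $\F=\F_A$ with a countable basis
$U_1\supseteq U_2\supseteq\cdots$. The homotopy limit of the $\K$-theory of
these quotients yields groups $\K^\F_*(A)$ and an exact sequence
\begin{equation}\label{eq:Milnor}
\limone \K_{*+1}\bigl(A/A(U_n)\bigr)\into \K^\F_*(A)\prto
\varprojlim \K_*\bigl(A/A(U_n)\bigr).
\end{equation}
The units of the quotients determine a class $u_A\in\K^\F_0(A)$. We call the
pair $(\F_A,u_A)$ the \emph{scale} of $A$, see Definition~\ref{def:scale}.

\begin{theorem}\label{thm:main}
Let $A$ and $B$ be separable nuclear $\Oi$-stable $C^*$-algebras with
primitive ideal space $X$. An invertible element $\alpha\in\KK(X;A,B)$ is
induced by a $^*$-isomorphism $A\to B$ over $X$ if and only if $\F_A=\F_B$ and
$\alpha_*(u_A)=u_B$. This isomorphism is unique up to asymptotic unitary
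equivalence.
\end{theorem}

If $A$ is stable, then $\F_A=\{X\}$ and $\K^\F_*(A)=0$. If $A$ is unital, then
$\K^\F_*(A)=\K_*(A)$ and $u_A=[1_A]$. These are the two cases of Kirchberg's
theorem.

Not every filter occurs. The ones that do are singled out by a topological
condition, which we call admissibility (Definition~\ref{def:admissible}).
The next theorem gives the range of the scale within a stable isomorphism
class. It needs no nuclearity.

\begin{theorem}\label{thm:modules}
Let $B$ be a separable $\Oi$-stable $C^*$-algebra with primitive ideal space
$X$. The scale of the algebra of compact operators defines a bijection from
the isomorphism classes of full countably generated Hilbert $B$-modules onto
the pairs $(\F,u)$, where $\F$ is an admissible filter on $X$ and
$u\in\K^\F_0(B)$.
\end{theorem}

For a continuous field $A$ over a compact metrizable space $X$, the filter
amounts to a second countable locally compact space $Z_A$ together with a
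continuous injection $Z_A\to X$. Its image is the set of points with unital
fibre, but its topology may be strictly finer than that of the image. If $X$
is finite-dimensional, then $Z_A$ alone classifies the fields with fibres
$\Ot$ and $\Ot\otimes\Comp$. In general the $\limone$-term in
\eqref{eq:Milnor} cannot be discarded, even for one-parameter fields with
rational $\K$-theory (Example~\ref{ex:phantom}).

Our proofs take place in multiplier algebras and rest on three facts:
\begin{itemize}
\item for a separable $\Oi$-stable algebra $A$, the natural map
$\K_*(\Mult(A))\to\K^{\F_A}_*(A)$ is an isomorphism
(Theorem~\ref{thm:multiplier});
\item subequivalence of multiplier projections is governed by the associated
filters (Lemma~\ref{lem:comparison});
\item full properly infinite projections are determined by their
$\K_0$-classes, by a theorem of Cuntz \cite{Cuntz}.
\end{itemize}
The first two are proved here. They use infinite sums as in the work of Mingo
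\cite{Mingo} and Cuntz--Higson \cite{CH} on stable algebras. Without
stability such sums need not converge, but they do when the summands escape to
infinity, and this turns out to be enough.

The starting point for this work was the theorem of Bentmann and Dadarlat
\cite{BD} that filtrated $\K$-theory classifies the fields over $[0,1]$ whose
fibres are stable UCT Kirchberg algebras with rational $\K$-theory. Like
\cite{DE} and \cite{Bentmann}, it relies on a classification of stable
algebras; the latter two papers also treat unital fields. Bunke's recent
description of $\E$-theory over a locally compact Hausdorff space by sheaves
\cite{Bunke} likewise concerns a stable invariant. The closest results known
to us for algebras that are neither stable nor unital are those of Restorff
and Ruiz \cite{RR} for algebras with one non-trivial ideal, and of Dadarlat
and Pasnicu \cite{DP} for fields over zero-dimensional spaces. In both
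settings the $\limone$-term vanishes. Hilbert modules over algebras of stable
rank one are classified by the Cuntz semigroup \cite{CEI}. For $\Oi$-stable
algebras that semigroup sees only the ideal generated by a module, and
Theorem~\ref{thm:modules} identifies what it misses.

We do not compute the groups $\KK(X;A,B)$. In particular, we do not address
the problem on coefficients raised at the end of \cite{BD}.
Section~\ref{sec:BP} contains an application of
Theorem~\ref{thm:multiplier} to algebras of real rank zero.

\section{Preliminaries}

We collect the results that we quote and then define the invariant. The zero
algebra counts as unital. We write $e_{ij}$ for matrix units, and $\sim$ and
$\precsim$ for Murray--von Neumann equivalence and subequivalence of
projections.

\subsection{$C^*$-algebras over topological spaces}

A $C^*$-algebra over $X$ is a $C^*$-algebra $A$ with a continuous map
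$\Prim(A)\to X$. It has an ideal $A(U)$ for each open set $U$, and we put
$A(X\setminus U)=A/A(U)$. Morphisms over $X$ preserve these ideals. When we
say that $A$ has primitive ideal space $X$, the map $\Prim(A)\to X$ is a
homeomorphism. In this case we write $\|a\|_x$ for the norm of $a\in A$ modulo
the primitive ideal $x\in X$. The function $x\mapsto\|a\|_x$ is lower
semicontinuous, the sets $\{x\mid\|a\|_x\ge t\}$ for $t>0$ are compact, and
$X$ is locally compact \cite[Section~3.3]{Dixmier}. Compact sets need not be
Hausdorff or closed.

Two $^*$-homomorphisms $\varphi,\psi\colon A\to B$ are \emph{asymptotically
unitarily equivalent} if there is a norm-continuous path $(w_t)_{t\ge0}$ of
unitaries in $\Mult(B)$ with $w_t\psi(a)w_t^*\to\varphi(a)$ for all $a\in A$.

\begin{theorem}[\cite{Kirchberg}, {\cite[Theorem~G]{Gabe}}]\label{thm:Kirchberg}
Let $A$ and $B$ be stable, separable, nuclear and $\Oi$-stable, with primitive
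ideal space $X$. Every invertible element of $\KK(X;A,B)$ is induced by a
$^*$-isomorphism over $X$, which is unique up to asymptotic unitary
equivalence.
\end{theorem}

\subsection{$\Oi$-stable $C^*$-algebras}

Among separable $C^*$-algebras, $\Oi$-stability passes to hereditary
subalgebras, stabilisations, quotients and extensions \cite{TW}. An
$\Oi$-stable algebra $A$ is purely infinite \cite{KR}: if $a,b\in A_+$ and $a$
lies in the ideal generated by $b$, then $a$ is a limit of elements $r^*br$.
Consequently, for each $\varepsilon>0$ there is $x\in A$ with
$x^*x=(a-\varepsilon)_+$ and $xx^*\in\overline{bAb}$.

By an \emph{approximate unit} of a separable algebra we always mean a sequence
$0=e_0,e_1,e_2,\ldots$ of positive contractions with $e_{n+1}e_n=e_n$. If $A$
is $\Oi$-stable, we write $A=A_0\otimes\Oi$ and choose the $e_n$ in
$A_0\otimes1$. We call such an approximate unit \emph{special}. It commutes
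with the unital copy $1\otimes\Oi$ of $\Oi$ in $\Mult(A)$.

\begin{theorem}[\cite{Cuntz}, {\cite[Proposition~4.1.4]{Rordam}}]\label{thm:Cuntz}
Let $D$ be a unital $C^*$-algebra that contains a full properly infinite
projection. Every element of $\K_0(D)$ is the class of such a projection, and
two such projections with the same class are equivalent.
\end{theorem}

\subsection{$\K$-theory along a filter}

We use three standard properties of $\K$-theory.
\begin{enumerate}
\item[(K1)] The inclusion of a full hereditary subalgebra induces an
isomorphism, also without separability \cite{Exel}.
\item[(K2)] If the algebras $D_n$ are stable, then the natural map
$\K_*(\prod D_n)\to\prod\K_*(D_n)$ is an isomorphism
\cite[Proposition~2.7.12]{WY}.
\item[(K3)] If $\Theta\colon M_2(D)\to M_2(D')$ is a $^*$-homomorphism with
$\Theta(x\otimes e_{ii})=\varphi_i(x)\otimes e_{ii}$ for $i=1,2$, then
$\varphi_1$ and $\varphi_2$ induce the same map.
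\end{enumerate}
For separable algebras over $X$, the maps in (K3) also have the same
$\KK(X)$-class. In particular, the class of $\varphi$ does not change under
conjugation by a multiplier partial isometry $V$ with $V^*V\varphi=\varphi$.

Let $\Ksp$ be the $\K$-theory spectrum functor on $C^*$-algebras, see for
instance \cite{Joachim}. It takes extensions to fibre sequences.

\begin{definition}
Let $\F$ be a filter of open subsets of $X$ with a countable basis; we allow
$\emptyset\in\F$. For a $C^*$-algebra $B$ over $X$, put
\[
\K^\F_*(B)=\pi_*\holim_{U\in\F}\Ksp\bigl(B/B(U)\bigr).
\]
\end{definition}

The homotopy limit may be computed along any decreasing basis $(U_n)$, and
\eqref{eq:Milnor} is its Milnor sequence. This is the spectrum-level version
of Phillips' representable $\K$-theory \cite{Phillips} for the inverse limit
of the algebras $B/B(U_n)$.

The functor $\K^\F_*$ is homotopy invariant, stable and half-exact. On
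separable algebras it therefore factors through $\E$-theory over $X$
\cite[Theorem~2.25]{DM}, and hence through $\KK(X)$. This defines the map
$\alpha_*$ in Theorem~\ref{thm:main}. By (K1), the inclusion of a full corner
induces an isomorphism on $\K^\F_*$.

\subsection{The scale}

Let $A$ be separable with primitive ideal space $X$, and let $\F_A$ be the set
of open $U\subseteq X$ for which $A/A(U)$ is unital.

\begin{lemma}\label{lem:basis}
Let $(e_n)$ be an approximate unit of $A$, and let $T_n$ be the ideal
generated by $(1-e_n)A$. The ideals $T_n$ decrease. A quotient $A/I$ is unital
if and only if $I\supseteq T_n$ for some $n$, and then $e_m$ maps to its unit
for all $m\ge n$. In particular, $\F_A$ is a filter with a countable basis.
\end{lemma}

\begin{proof}
The ideals decrease because $1-e_{n+1}=(1-e_n)(1-e_{n+1})$. The element $e_n$
is a unit modulo $T_n$. If $A/I$ is unital, then the images of the $e_n$
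converge to $1$ in norm, so one of them is invertible. Since $e_{n+1}e_n=e_n$,
the next one equals $1$.
\end{proof}

For $U\in\F_A$, the quotient map extends to a unital surjection
$\Mult(A)\to A/A(U)$. These maps are compatible, so they induce a homomorphism
\[
\rho_A\colon\K_*(\Mult(A))\to\K^{\F_A}_*(A).
\]

\begin{definition}\label{def:scale}
The \emph{scale} of $A$ is the pair $(\F_A,u_A)$, where $u_A=\rho_A[1]$.
\end{definition}

Now let $C$ be separable with primitive ideal space $X$. Call a projection
$P\in\Mult(C)$ \emph{strictly full} if $PCP$ is a full corner of $C$. In that
case we put $\F_P=\F_{PCP}$, and we let $u_P\in\K_0^{\F_P}(C)$ be the image of
$u_{PCP}$.

We say that a multiplier of $C$ is \emph{compact modulo $U$} if its image in
$\Mult(C/C(U))$ lies in $C/C(U)$. Thus $U\in\F_P$ if and only if $P$ is
compact modulo $U$. Equivalent projections have the same scale, by (K3).
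Since $\Mult(PCP)=P\Mult(C)P$, we have
\begin{equation}\label{eq:natural}
u_P=\rho_C[P]\qquad\text{whenever }\F_P=\F_C.
\end{equation}

\section{$\K$-theory of multiplier algebras}

\begin{theorem}\label{thm:multiplier}
If $A$ is separable and $\Oi$-stable, then
$\rho_A\colon\K_*(\Mult(A))\to\K^{\F_A}_*(A)$ is an isomorphism.
\end{theorem}

\begin{proof}
Choose a special approximate unit $(e_n)$, and let $T_n$ be as in
Lemma~\ref{lem:basis}. Let $J_n$ be the kernel of $\Mult(A)\to A/T_n$. The
fibre of the map $\Ksp(\Mult(A))\to\holim\Ksp(A/T_n)$ is $\holim\Ksp(J_n)$.
By the Milnor sequence, it suffices to show that $\varprojlim$ and $\limone$
of the tower $\K_*(J_n)$ both vanish.

Consider the decreasing hereditary subalgebras
\[
D_n=\overline{(1-e_n)\Mult(A)(1-e_n)}\subseteq J_n.
\]
If $x\in J_n$, then $x=xe_n+x(1-e_n)$ with $xe_n\in J_n\cap A=T_n$. So $1-e_n$
generates $J_n$ as an ideal of $\Mult(A)$, and $D_n$ is full in $J_n$. By (K1)
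we may replace our tower by $G_n=\K_*(D_n)$. Write $\iota\colon G_{n+1}\to G_n$
for the connecting maps. We must show that
\[
\delta\colon\prod_{n\ge1}G_n\to\prod_{n\ge1}G_n,\qquad
\delta(g)_n=g_n-\iota g_{n+1},
\]
is bijective. We construct its inverse by summation.

Choose isometries $s_{n,i}\in1\otimes\Oi$, for $n,i\ge1$, with pairwise
orthogonal ranges. They commute with every $e_k$, so they are multipliers of
every $D_k$. Define
\[
\theta_{m,n}\colon\Mult(A)\otimes\Comp\to\Mult(A),\qquad
\theta_{m,n}(x\otimes e_{ij})=s_{m,i}\,x\,s_{n,j}^*.
\]
These maps are contractive and send $D_k\otimes\Comp$ into $D_k$. They satisfy
\[
\theta_{m,n}(x)^*=\theta_{n,m}(x^*),\qquad
\theta_{l,m}(x)\,\theta_{m',n}(y)=
\begin{cases}\theta_{l,n}(xy)&\text{if }m=m',\\0&\text{otherwise.}\end{cases}
\]
The $^*$-homomorphism $\theta_{n,n}$ induces the canonical isomorphism
$\K_*(D_k\otimes\Comp)\cong G_k$, by (K3).

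Put $\Pi_k=\prod_{n\ge k}(D_n\otimes\Comp)$. For $x\in\Pi_k$, let
\[
\Sigma_k(x)=\sum_{n\ge k}\theta_{n,n}(x_n).
\]
The summands are orthogonal, so the partial sums are bounded. The element
$e_j$ annihilates $D_n$ on both sides if $n>j$. Hence the series converges
strictly in $\Mult(A)$. The sum over $n>k$ is fixed by $1-e_k$ on both sides,
so $\Sigma_k(x)\in D_k$. Thus $\Sigma_k\colon\Pi_k\to D_k$ is a
$^*$-homomorphism.

By (K2), $\Sigma_k$ induces a map $\sigma_k\colon\prod_{n\ge k}G_n\to G_k$.
We view $\sigma_k$ as defined on $\prod_{n\ge1}G_n$ and put
$\sigma=(\sigma_k)_{k\ge1}$. Splitting off the first summand of $\Sigma_k$
gives
\begin{equation}\label{eq:sum}
\sigma_k(g)=g_k+\iota\sigma_{k+1}(g),
\end{equation}
that is, $\delta\sigma=\id$.

Next we claim that
\begin{equation}\label{eq:shift}
\sigma_k\bigl((\iota g_{n+1})_n\bigr)=\iota\sigma_{k+1}(g).
\end{equation}
The two sides are induced by the $^*$-homomorphisms $\Pi_{k+1}\to D_k$ that
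send $x$ to $\sum_{n>k}\theta_{n-1,n-1}(x_n)$ and to
$\sum_{n>k}\theta_{n,n}(x_n)$. With matrix indices $a,b\in\{0,1\}$, these are
the diagonal corners of the $^*$-homomorphism
\[
M_2(\Pi_{k+1})\to M_2(D_k),\qquad
x\otimes e_{ab}\mapsto\sum_{n>k}\theta_{n-a,n-b}(x_n)\otimes e_{ab}.
\]
These series converge strictly to elements of $D_k$ for the same reasons as
before. So \eqref{eq:shift} follows from (K3). Together, \eqref{eq:sum} and
\eqref{eq:shift} give $\sigma\delta=\id$.
\end{proof}

The uniqueness part of Theorem~\ref{thm:main} needs a continuous version of
this argument. It is the Eilenberg swindle familiar from localisation
algebras, see \cite{WY}.

\begin{lemma}\label{lem:null}
Let $B$ be separable and $\Oi$-stable. Let $N$ be the $C^*$-algebra of
bounded, uniformly norm-continuous functions $x\colon[0,\infty)\to\Mult(B)$
such that $x_t\to0$ strictly as $t\to\infty$. Then $\K_*(N)=0$.
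\end{lemma}

\begin{proof}
Choose a special approximate unit $(e_k)$, and isometries
$s_0,s_1,\ldots\in1\otimes\Oi$ with orthogonal ranges. For $x\in N$, put
\[
\sigma(x)_t=\sum_{n\ge0}s_nx_{t+n}s_n^*.
\]
For a finite set $S$ of indices we have
\[
\Bigl\|\sum_{n\in S}s_nx_{t+n}s_n^*e_k\Bigr\|=\max_{n\in S}\|x_{t+n}e_k\|,
\]
and similarly with $e_k$ on the left. So the series converges strictly, and
$\sigma(x)_t\to0$ strictly as $t\to\infty$. The function $\sigma(x)$ is
uniformly continuous because $x$ is. Thus $\sigma$ is an endomorphism of $N$.

In the same way, $\sigma^r(x)_t=\sum_{n\ge1}s_nx_{t+n-r}s_n^*$, for
$r\in[0,1]$, defines a homotopy of endomorphisms. The map $\sigma$ is the
orthogonal sum of $\sigma^0$ and conjugation by $s_0$. Moreover, $\sigma$ and
$\sigma^1$ are the diagonal corners of the endomorphism of $M_2(N)$ given by
\[
x\otimes e_{ab}\mapsto
\Bigl(t\mapsto\sum_{n\ge0}s_{n+a}x_{t+n}s_{n+b}^*\Bigr)\otimes e_{ab},
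\qquad a,b\in\{0,1\}.
\]
By (K3) we get $\sigma_*=\id+\sigma^0_*=\id+\sigma_*$, so $\K_*(N)=0$.
\end{proof}

\section{Projections in multiplier algebras}

\subsection{Comparison}

In this subsection $C$ is separable and $\Oi$-stable, and $P,Q\in\Mult(C)$ are
strictly full projections.

\begin{lemma}\label{lem:comparison}
We have $P\precsim Q$ if and only if $\F_Q\subseteq\F_P$.
\end{lemma}

\begin{proof}
Necessity is clear. Assume $\F_Q\subseteq\F_P$. The algebra $QCQ$ is
$\Oi$-stable. So it has a special approximate unit $(f_k)$, and there are
$s_1,s_2,\ldots\in Q\Mult(C)Q$ that commute with all $f_k$ and satisfy
$s_n^*s_n=Q$ and $s_m^*s_n=0$ for $m\ne n$.

Let $C_k=\overline{(Q-f_k)C(Q-f_k)}$, and let $I_k$ be the ideal of $C$
generated by $C_k$. These ideals decrease, and $I_0=C$. Modulo $I_k$, the
projection $Q$ equals $f_k$. So $Q$ is compact modulo $I_k$, and by hypothesis
so is $P$.

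Let $(e_n)$ be an approximate unit of $PCP$, and put $d_n=e_n-e_{n-1}$ for
$n\ge1$. By Lemma~\ref{lem:basis}, for each $k$ we have $d_n\in I_k$ for all
large $n$. Hence there are integers $k(n)\to\infty$ with $d_n\in I_{k(n)}$ for
all $n$. Apply pure infiniteness to $d_n$ and a strictly positive element of
$C_{k(n)}$. This gives $x_n\in QCP$ with
\[
x_nx_n^*\in C_{k(n)},\qquad\|x_n^*x_n-d_n\|<2^{-n-1}.
\]

We claim that $V=\sum_ns_nx_n$ converges strictly. The partial sums are
bounded because the $s_n$ have orthogonal ranges. For $c\in C$ we have
\[
\Bigl\|\sum_{n=l}^m s_nx_nc\Bigr\|^2
\le\|c^*(e_m-e_{l-1})c\|+2^{-l}\|c\|^2,
\]
which tends to $0$ as $l,m\to\infty$. On the other side,
$f_js_nx_n=s_nf_jx_n=0$ as soon as $k(n)>j$, and $cf_j\to cQ$ for every
$c\in C$. This proves the claim.

Now $V\in Q\Mult(C)P$ and $\|V^*V-P\|\le1/2$. So $V^*V$ is invertible in
$P\Mult(C)P$, and $V(V^*V)^{-1/2}$ implements $P\precsim Q$.
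\end{proof}

\begin{theorem}\label{thm:projections}
We have $P\sim Q$ if and only if $\F_P=\F_Q$ and $u_P=u_Q$.
\end{theorem}

\begin{proof}
Only sufficiency remains to be shown. Replacing $C$, $P$ and $Q$ by $M_2(C)$,
$\diag(P,0)$ and $\diag(0,Q)$, we may assume that $PQ=0$. Passing to the full
corner defined by $P+Q$, we may assume that $P+Q=1$. Then
$\F_C=\F_P\cap\F_Q=\F_P=\F_Q$. By \eqref{eq:natural} and
Theorem~\ref{thm:multiplier}, we have $[P]=[Q]$ in $\K_0(\Mult(C))$.

Lemma~\ref{lem:comparison} gives $P\precsim Q$ and $Q\precsim P$, so both
projections are full in $\Mult(C)$. They are properly infinite because $PCP$
and $QCQ$ are $\Oi$-stable. Now apply Theorem~\ref{thm:Cuntz}.
\end{proof}

\subsection{The range of the scale}

\begin{definition}\label{def:admissible}
A filter $\F$ of open subsets of $X$ is \emph{admissible} if it has a
countable basis and the following hold.
\begin{enumerate}
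\item[(i)] The set $X\setminus U$ is compact for every $U\in\F$.
\item[(ii)] For every $U\in\F$ there is $U'\in\F$ such that, for every
$U''\in\F$, the set $U'\setminus U''$ is contained in a compact subset of $U$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:admissible}
The filter $\F_A$ of a separable $C^*$-algebra $A$ is admissible.
\end{lemma}

\begin{proof}
Condition (i) holds because unital algebras have compact primitive ideal
space. For (ii), write $T_n=A(U_n)$ in the notation of Lemma~\ref{lem:basis},
and let $m>n+1$. The elements $c=e_m-e_{n+1}$ and $c'=e_{m+1}-e_n$ satisfy
$c'c=c$ and $c'=(1-e_n)e_{m+1}\in T_n$.

Let $x\in U_{n+1}\setminus U_m$. Modulo $x$ we have $e_m=1$ and $e_{n+1}\ne1$.
So $\|c\|_x\ne0$, which forces $\|c'\|_x=1$. Hence $U_{n+1}\setminus U_m$ lies
in the compact subset $\{x\mid\|c'\|_x\ge1\}$ of $U_n$.
\end{proof}

For the converse we produce a projection from a scaling element. This device
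is due to Blackadar and Cuntz \cite{BC}; Pasnicu and R{\o}rdam \cite{PR}
used it for purely infinite algebras with compact primitive ideal space.

\begin{proposition}\label{pro:existence}
Let $B$ be separable and $\Oi$-stable with primitive ideal space $X$, and let
$\F$ be an admissible filter on $X$. There is a strictly full projection
$P\in\Mult(B\otimes\Comp)$ with $\F_P=\F$.
\end{proposition}

\begin{proof}
Choose a decreasing basis $X=U_0=U_1\supseteq U_2\supseteq\cdots$ of $\F$ such
that each pair $(U_n,U_{n+1})$ has the property of $(U,U')$ in (ii). For
$n=0,1$ this property follows from (i). We first find compact sets
$L_n\subseteq U_n$ with
\begin{equation}\label{eq:cover}
U_{n+1}\subseteq\bigcup_{k\ge n}L_k\qquad\text{for all }n\ge0.
\end{equation}

By local compactness, there are compact sets $L_n\subseteq U_n$ whose
interiors $V_n$ satisfy $U_{n+1}\subseteq V_n\cup U_{n+2}$. By induction,
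$U_{n+1}\subseteq V_n\cup\dots\cup V_{k-2}\cup U_k$ for all $k\ge n+2$. So if
$L\subseteq U_{n+1}$ is compact, then $L\setminus(V_n\cup\dots\cup V_{k-2})$
is a compact subset of $U_k$, and we may add it to $L_k$. Each $U_{n+1}$ is a
countable union of compact sets $L$. We perform this enlargement for each of
the countably many pairs $(n,L)$, using a different index $k\ge n+2$ each
time. Then \eqref{eq:cover} holds.

Write $B=B_0\otimes\Oi$. Let $s_0,s_1,\ldots\in1\otimes\Oi$ be isometries with
orthogonal ranges, viewed as multipliers of $B\otimes\Comp$. The norm function
of a strictly positive element of $B_0(U_k)$ is bounded below on $L_k$. By
functional calculus we obtain positive contractions
$y_k\in B_0(U_k)\otimes1$ with $\|y_k\|_x=1$ for all $x\in L_k$.

Let $f\colon[0,1]\to[0,1]$ be continuous, equal to $0$ on $[0,\frac14]$ and to
$1$ on $[\frac12,1]$. Put $z_k=(y_k-\frac12)_+$ and
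\[
y=\sum_{k\ge0}f(y_k)\otimes e_{kk},\qquad
z=\sum_{k\ge0}z_k\otimes e_{kk},\qquad
z^{(n)}=\sum_{k\ge\max(n-1,0)}2^{-k}z_k\otimes e_{kk}.
\]
The first two series converge strictly and the last one in norm. All these
elements commute with the $s_j$, and $yz=z$ and $yz^{(n)}=z^{(n)}$.

By \eqref{eq:cover} and $U_0=U_1$, the element $y_n\otimes e_{nn}$ lies in the
ideal generated by $z^{(n)}$. Since $f$ vanishes on $[0,\frac14]$, pure
infiniteness yields $x_n\in B\otimes\Comp$ with
\[
x_n^*x_n=f(y_n)\otimes e_{nn},\qquad
x_nx_n^*\in\overline{z^{(n)}(B\otimes\Comp)z^{(n)}}.
\]
As a matrix, $x_n$ is supported in column $n$ and in the rows $k\ge n-1$.
Hence $w=\sum_{n\ge0}s_{n+1}x_n$ converges strictly. It satisfies $w^*w=y$ and
$yw=w$. It follows that $(1-y)^{1/2}w=0$, so $v=w+(1-y)^{1/2}$ is an isometry.
Put
\[
P=1-vv^*.
\]
The element $a=s_0zs_0^*$ satisfies $ya=a$ and $w^*a=0$. So $v^*a=0$, that is,
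$Pa=a$. The sets $L_k$ cover $X$, so the $z_k$ generate $B$ as an ideal.
Therefore $P$ is strictly full.

Modulo $U_m$, the elements $y_n$ and $x_n$ vanish for $n\ge m$. So $v-1$ is
compact modulo $U_m$, and hence so is $P$. This shows $\F\subseteq\F_P$.

Conversely, let $P$ be compact modulo $U$. Then so is $z=s_0^*Pas_0$, and the
norms of the $z_k$ in $B/B(U)$ tend to $0$. Since $\|z_k\|_x=\frac12$ on
$L_k$, we get $L_k\subseteq U$ for all large $k$. By \eqref{eq:cover}, the set
$U$ contains some $U_n$. Thus $U\in\F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modules}]
By Kasparov's stabilisation theorem, isomorphism classes of full countably
generated Hilbert $B$-modules correspond to equivalence classes of strictly
full projections $P\in\Mult(B\otimes\Comp)$. The compact operators on the
module form the corner $P(B\otimes\Comp)P$. So the map is well defined by
Lemma~\ref{lem:admissible} and injective by Theorem~\ref{thm:projections}.

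Given $(\F,u)$, choose $P$ as in Proposition~\ref{pro:existence} and put
$A=P(B\otimes\Comp)P$. Identify $\K^\F_0(A)$ with $\K^\F_0(B)$. By
Theorems~\ref{thm:multiplier} and~\ref{thm:Cuntz}, there is a full properly
infinite projection $P'\in\Mult(A)$ with $\rho_A[P']=u$. Since $P'$ is full in
$\Mult(A)$, it is strictly full and $\F_{P'}=\F_A=\F$. Finally, $u_{P'}=u$ by
\eqref{eq:natural}.
\end{proof}

\section{Classification results}

\subsection{The isomorphism theorem}

It remains to show that asymptotic unitary equivalence can be destabilised.
We use the $2\times2$ matrix trick in a relative commutant, as in \cite{Gabe}.

\begin{proposition}\label{pro:unique}
Let $B$ be separable and $\Oi$-stable, and let $\varphi,\psi\colon A\to B$ be
$^*$-isomorphisms. If $\varphi\otimes\id_\Comp$ and $\psi\otimes\id_\Comp$ are
asymptotically unitarily equivalent, then so are $\varphi$ and $\psi$.
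\end{proposition}

\begin{proof}
Compress an implementing path of unitaries by $1\otimes e_{11}$. This gives a
norm-continuous path of contractions $v_t\in\Mult(B)$ such that
$v_t\psi(a)-\varphi(a)v_t\to0$ for all $a\in A$, and such that $1-v_t^*v_t$
and $1-v_tv_t^*$ tend to $0$ strictly. After a reparametrisation, $v$ belongs
to the algebra $\mathcal U$ of bounded uniformly continuous functions
$[0,\infty)\to\Mult(B)$. Let
\[
D=\bigl\{x\in M_2(\mathcal U)\bigm|
[x_t,\diag(\varphi(a),\psi(a))]\to0\text{ for all }a\in A\bigr\}.
\]
Let $N$ be as in Lemma~\ref{lem:null}. Since $\varphi$ and $\psi$ are
surjective, $M_2(N)$ consists of the elements of $M_2(\mathcal U)$ that
asymptotically annihilate all $\diag(\varphi(a),\psi(a))$ on both sides. So it
is an ideal of $D$.

The element $v\otimes e_{12}\in D$ implements an equivalence between
$P=1\otimes e_{11}$ and $Q=1\otimes e_{22}$ modulo $M_2(N)$. As $\K_0(N)=0$,
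we get $[P]=[Q]$ in $\K_0(D)$. The ideal of $D$ generated by $P$ contains
$N\otimes e_{11}$, hence $M_2(N)$, hence $Q$. So $P$ is full in $D$, and
likewise $Q$.

To see that $P$ and $Q$ are properly infinite, write
$B=B_0\otimes\bigotimes_{k\ge0}\Oi$. Let $s_1,s_2$ be two of the canonical
generators of $\Oi$. In $\Oi\otimes\Oi$, the projections
$1-\sum_is_is_i^*\otimes1$ and $1-\sum_i1\otimes s_is_i^*$ are equivalent by
Theorem~\ref{thm:Cuntz}. So some unitary maps $s_i\otimes1$ to $1\otimes s_i$
for $i=1,2$. The unitary group of $\Oi\otimes\Oi\cong\Oi$ is connected
\cite{Cuntz}, so the two pairs are joined by a path of pairs of isometries
with orthogonal ranges.

For $t\in[k,k+1]$, run through this path in the tensor factors $k$ and $k+1$.
We obtain isometries $r_1,r_2\in\mathcal U$ with orthogonal ranges that
asymptotically commute with $B$. The elements $r_i\otimes e_{jj}$ belong to
$D$ and show that $P$ and $Q$ are properly infinite.

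By Theorem~\ref{thm:Cuntz}, $P\sim Q$ in $D$. A partial isometry from $Q$ to
$P$ has the form $w\otimes e_{12}$ with $w\in\mathcal U$ unitary, and
$w_t\psi(a)w_t^*\to\varphi(a)$ for all $a\in A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
An isomorphism over $X$ clearly preserves the scale. Conversely, suppose that
$\alpha$ preserves it. By Theorem~\ref{thm:Kirchberg}, $\alpha$ is induced by
an isomorphism $\Phi\colon A\otimes\Comp\to B\otimes\Comp$ over $X$. Consider
the projections $P=\Phi(1\otimes e_{11})$ and $Q=1\otimes e_{11}$ in
$\Mult(B\otimes\Comp)$. Their scales are $(\F_A,\alpha_*u_A)$ and
$(\F_B,u_B)$. By Theorem~\ref{thm:projections}, there is
$V\in\Mult(B\otimes\Comp)$ with $V^*V=P$ and $VV^*=Q$. The formula
\[
\varphi(a)\otimes e_{11}=V\Phi(a\otimes e_{11})V^*
\]
defines an isomorphism $\varphi\colon A\to B$ over $X$, and its class is
$\alpha$ by (K3). Uniqueness follows from Theorem~\ref{thm:Kirchberg} and
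Proposition~\ref{pro:unique}.
\end{proof}

\begin{corollary}\label{cor:O2}
Two separable nuclear $\Ot$-stable $C^*$-algebras $A$ and $B$ are isomorphic
if and only if there is a homeomorphism $\Prim(A)\to\Prim(B)$ that carries
$\F_A$ onto $\F_B$.
\end{corollary}

\begin{proof}
Use the homeomorphism to view both algebras over one space $X$. Both are
$\Oi$-stable and zero objects for $\KK(X)$, so their groups $\K^\F_*$ vanish.
Apply Theorem~\ref{thm:main} to $\alpha=0$.
\end{proof}

\subsection{Continuous fields}

Let $X$ be compact and metrizable. By a \emph{locus} in $X$ we mean a subset
$Z\subseteq X$ equipped with a second countable locally compact topology for
which the inclusion $Z\to X$ is continuous.

\begin{lemma}\label{lem:locus}
The rule $Z\mapsto\{X\setminus Y\mid Y\subseteq Z\text{ compact}\}$ is a
bijection from the loci in $X$ onto the admissible filters on $X$.
\end{lemma}

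\begin{proof}
On a compact subset of a locus, the two topologies agree. So a locus is
determined by its compact subsets, and their complements form a filter with a
countable basis. If $Y\subseteq Z$ is compact, choose a compact neighbourhood
$Y'$ of $Y$ in $Z$. For any compact $Y''\subseteq Z$, the set $Y''\setminus Y'$
lies in the compact set $Y''\setminus\operatorname{int}_ZY'$, which misses
$Y$. So the filter is admissible.

Conversely, an admissible filter has a basis $(X\setminus Y_n)$, with $Y_n$
increasing, such that $Y_{n+1}$ is a neighbourhood of $Y_n$ in $Y_m$ for all
$m>n$. Give $Z=\bigcup Y_n$ the inductive limit topology. The interior $O_n$
of $Y_{n+1}$ in $Y_{n+2}$ contains $Y_n$. It is open in every $Y_m$ with
$m\ge n+2$, because $Y_{n+2}$ is a neighbourhood of $Y_{n+1}$ in $Y_m$. So the
sets $O_n\subseteq Y_{n+1}$ form an increasing open cover of $Z$. Hence $Z$ is
a locus, and its compact subsets are the closed subsets of the $Y_n$.
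\end{proof}

From now on, $X$ is also finite-dimensional. A \emph{field} means a separable
continuous $C(X)$-algebra whose fibres are Kirchberg algebras, unital or not.
A field $A$ is nuclear and has primitive ideal space $X$, and it is
$\Oi$-stable by \cite{HRW}. Morphisms over $X$ are the $C(X)$-linear ones. The
locus $Z_A$ corresponding to $\F_A$ is the \emph{unital locus} of $A$. A
closed set $Y\subseteq X$ is a compact subset of $Z_A$ if and only if $A(Y)$
is unital. Theorems~\ref{thm:main} and~\ref{thm:modules} now read as follows.

\begin{corollary}\label{cor:fields}
Let $B$ be a field. The $C(X)$-linear isomorphism classes of fields $A$ with
$A\otimes\Comp\cong B\otimes\Comp$ over $X$ correspond bijectively to the
pairs $(Z,[u])$. Here $Z$ is a locus in $X$, with associated filter $\F$, and
$[u]$ is an orbit in $\K^\F_0(B)$ under the group of invertible elements of
$\KK(X;B,B)$.
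\end{corollary}

\begin{example}
A field whose fibres are $\Ot$ or $\Ot\otimes\Comp$ is $\Ot$-stable by
\cite{HRW}. So these fields are classified by their unital loci, and every
locus occurs. The fields with all fibres $\Ot$ correspond to the loci with
underlying set $X$. Only the locus $X$ itself gives a unital field; that field
is trivial, as was shown by Dadarlat \cite{D1}. Over $[0,1]$, the loci
$[0,t)\sqcup[t,1]$ for $0<t\le1$ already give a continuum of others.
\end{example}

When the $\limone$-term vanishes, the scale can be read off from the units,
and existing $\K$-theoretic classifications extend directly. We spell this out
for the filtrated $\K$-theory $\FK$ of \cite{BD}. It consists of the groups
$\K_*(A(Y))$ for all intervals $Y\subseteq[0,1]$ and the six-term sequence
maps between them. Every closed set $Y\subseteq[0,1]$ is a decreasing
intersection of finite unions of closed intervals. By continuity of
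$\K$-theory, a homomorphism $\FK(A)\to\FK(B)$ therefore induces maps
$\K_*(A(Y))\to\K_*(B(Y))$ for all closed $Y$.

\begin{corollary}\label{cor:interval}
Let $A$ and $B$ be fields over $[0,1]$ whose fibres satisfy the
\textup{UCT} and have rational $\K$-theory. Suppose that $Z_A=Z_B$. Let
$(Y_n)$ be a cofinal increasing sequence of compact subsets of this locus, and
assume that $\limone\K_1(B(Y_n))=0$. Then an isomorphism $\FK(A)\cong\FK(B)$
lifts to a $C[0,1]$-linear $^*$-isomorphism if and only if it maps
$[1_{A(Y_n)}]$ to $[1_{B(Y_n)}]$ for all $n$.
\end{corollary}

\begin{proof}
Necessity is clear. By \cite[Theorem~1.1]{BD}, the given isomorphism lifts to
an isomorphism $A\otimes\Comp\cong B\otimes\Comp$ over $[0,1]$, and hence to
an invertible $\KK([0,1])$-class $\alpha$. If the classes of the units are
preserved, then $\alpha_*u_A=u_B$ by \eqref{eq:Milnor}. Apply
Theorem~\ref{thm:main}.
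\end{proof}

The hypothesis on $\limone$ holds, for instance, if the $\Q$-vector spaces
$\K_1(B(Y_n))$ are finite-dimensional. It cannot be omitted.

\begin{example}\label{ex:phantom}
Let $D$ be a UCT Kirchberg algebra with $\K_0(D)=0$ and $\K_1(D)=\Q$. The
$c_0$-direct sum
\[
B_0=\bigoplus_{k\ge1}C_0\bigl((\tfrac1{k+1},1]\bigr)\otimes D
\]
is a separable nuclear continuous $C[0,1]$-algebra. By
\cite[Theorem~2.5]{D2}, it is $\KK([0,1])$-equivalent to a field $B$. The
fibres of $B$ satisfy the UCT and have rational $\K$-theory.

Take the locus $Z=(0,1]$ and $Y_n=[\frac1n,1]$. Over $Y_n$, the $k$th summand
of $B_0$ is contractible if $k<n$ and equals $C(Y_n)\otimes D$ if $k\ge n$. So
$\K_0(B(Y_n))=0$ and $\K_1(B(Y_n))=\bigoplus_{k\ge n}\Q$, with the inclusions
as connecting maps. By \eqref{eq:Milnor},
\[
\K^\F_0(B)\cong\prod_{k\ge1}\Q\Bigm/\bigoplus_{k\ge1}\Q\ne0.
\]
Corollary~\ref{cor:fields} provides fields $A$ and $A'$, stably isomorphic to
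$B$ and with unital locus $(0,1]$, such that $u_A=0$ and $u_{A'}\ne0$. They
have the same filtrated $\K$-theory. Their restrictions to each
$[\frac1n,1]$ are isomorphic unital fields, because $\K_0(B(Y_n))=0$. But $A$
and $A'$ are not isomorphic.
\end{example}

\section{A remark on real rank zero}\label{sec:BP}

Brown and Pedersen \cite[Remarks~3.22]{BP} conjectured that
$\K_1(\Mult(A))=0$ for every $\sigma$-unital $C^*$-algebra $A$ of real rank
zero with $\K_1(A)=0$. Thiel \cite{Thiel} disproved their two companion
conjectures, which concern the real rank of $\Mult(A)$ and of $\Mult(A)/A$. A
stable algebra cannot refute the conjecture on $\K_1$, since its multiplier
algebra has trivial $\K$-theory \cite{Mingo,CH}. We are not aware of an
earlier counterexample. Ours is a full corner in a stable extension similar to
Thiel's examples.

\begin{corollary}
There is a separable nuclear $C^*$-algebra $A$ of real rank zero with
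$\K_0(A)=\K_1(A)=0$ and $\K_1(\Mult(A))\cong\Z$.
\end{corollary}

\begin{proof}
Let $T$ and $D$ be stable UCT Kirchberg algebras with $\K_*(T)=(\Z,0)$ and
$\K_*(D)=(0,\Z)$. By the UCT, the map
$\KK_1(D,T)\to\Hom(\K_1(D),\K_0(T))$ is surjective. So there is an extension
$T\into B\prto D$ whose index map is an isomorphism. The algebra $B$ is
separable, nuclear and $\Oi$-stable, and $\K_*(B)=0$. It has real rank zero
because $T$ and $D$ do and $\K_0(B)\to\K_0(D)$ is surjective
\cite[3.14 and~3.15]{BP}.

The space $X=\Prim(B)$ is finite, so every filter on it is admissible. Write
$T=B(U)$ and take $\F=\{U,X\}$. By Proposition~\ref{pro:existence}, there is a
full corner $A$ of $B\otimes\Comp$ with $\F_A=\F$. It has real rank zero and
trivial $\K$-theory. Theorem~\ref{thm:multiplier} gives
$\K_1(\Mult(A))\cong\K^\F_1(B)=\K_1(D)=\Z$.
\end{proof}

\end{document}
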